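\documentclass[11pt, reqno]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\sirr}{sirr}
\DeclareMathOperator{\cg}{cov.gon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

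\begin{document}

\title[Degrees of irrationality in products of projective spaces]
{The degree of irrationality of hypersurfaces \\ in products of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general complex hypersurface of any multidegree
$(d_1,\dots,d_r)$ in $(\bP^N)^r$, with $r\geq 3$ and $N\geq 400$, has degree of
irrationality $\min d_i$. In the Fano range, the stable degree of irrationality has
the same value. We also let the dimension of one factor grow, up to a bound
exponential in $N$, and locate asymptotically the point at which these invariants
drop by one. For the proof, we degenerate to a hypersurface which is singular along
a subvariety of large covering gonality, with a tangent cone that has no points of
small degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective variety. The \emph{degree of irrationality}
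$\irr(X)$ is the least degree of a dominant rational map $X\dra\bP^{\dim X}$, and the
\emph{stable degree of irrationality} $\sirr(X)$ is the minimum of
$\irr(X\times\bP^s)$ over all $s\geq 0$. Thus
\begin{equation*}
    1\leq \sirr(X)\leq \irr(X),
\end{equation*}
and the two invariants equal $1$ exactly when $X$ is stably rational, respectively
rational. A general hypersurface of multidegree $(d_1,\dots,d_r)$ in a product of
projective spaces has a map of degree $d_i$ to a rational variety, given by
projecting from a point of the $i$th factor. The problem is to decide whether one can
do better. Our main result is the following:

\begin{theorem}
\label{thm:equal}
    Let $r\geq 3$ and $N\geq 400$, and let $X\subset(\bP^N)^r$ be a very general
    hypersurface of any multidegree $(d_1,\dots,d_r)$ with all $d_i\geq 1$. Then
    \begin{equation*}
        \irr(X)=\min\{d_1,\dots,d_r\}.
    \end{equation*}
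    If this minimum is less than $4N$, in particular if $X$ is Fano, then it also
    equals $\sirr(X)$.
\end{theorem}

If one factor is much larger than the others, then the hypersurface contains a
constant section over the other factors, and projecting from it saves one sheet. Our
second result describes this transition. It also covers products of two factors, and
much smaller values of $N$ when the degrees are small. We write
$\binom{a}{\leq b}=\sum_{j=0}^{b}\binom{a}{j}$.

\begin{theorem}
\label{thm:unequal}
    Let $r\geq 2$ and $n\geq N$, and let $X\subset(\bP^N)^{r-1}\times\bP^n$ be a very
    general hypersurface of multidegree $(d_1,\dots,d_{r-1},e)$, with all degrees at
    least $2$. Put $d=\min\{d_1,\dots,d_{r-1}\}$ and $\mu=\min\{d,e\}$, and assume
    that $N\geq \mu+2\log_2\mu+6$.
    \begin{enumerate}
        \item If $e>d$, then $\irr(X)=\sirr(X)=d$ for $n<2^{(r-1)N-1}$.
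        \item If $e\leq d$, put
        \begin{equation*}
            g=\prod_{i=1}^{r-1}\binom{N-e+1}{\leq d_i},\qquad
            h=\prod_{i=1}^{r-1}\binom{N+d_i}{d_i}.
        \end{equation*}
        Then
        \begin{equation*}
            \irr(X)=\sirr(X)=
            \begin{cases}
                e & \text{if $n\leq g-e$, and $r\geq 3$ or $e<d$,}\\
                e-1 & \text{if $h\leq n<2^{(r-1)N-1}$.}
            \end{cases}
        \end{equation*}
    \end{enumerate}
\end{theorem}

For a fixed multidegree, $g/h\to 1$ as $N\to\infty$, so the first range in (2) is
asymptotically optimal. For example, when $r\geq 3$, very general hypersurfaces of
multidegree $(2,\dots,2)$ pass from stably irrational to rational at
$n\sim(N^2/2)^{r-1}$. We do not determine the invariants in the window $g-e<n<h$,
or for bidegree $(e,e)$ with $n<h$.

We briefly review earlier work. The degree of irrationality goes back to Moh and
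Heinzer \cite{MH}. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite{BDELU}
showed that it equals $d-1$ for a very general hypersurface of large degree $d$ in
projective space, and Yang \cite{Yang} treated the stable version. The result
closest to ours is due to Stapleton and Ullery \cite{SU}. They proved that a very
general hypersurface $X\subset\bP^{n_1}\times\dots\times\bP^{n_r}$, with $r\geq 2$,
satisfies
\begin{equation}
\label{eq:SU}
    \irr(X)=\min_i d_i \qquad\text{if}\qquad \min_i\,(d_i-n_i-1)\geq\max_i n_i.
\end{equation}
These results rely on the positivity of the canonical bundle of $X$. For Fano
hypersurfaces of small index in projective space, Chen and Stapleton \cite{CS}
obtained lower bounds tending to infinity by reduction to positive characteristic.
For Fano hypersurfaces in products, attention has centered on stable rationality; see
for instance \cite{NO}. Following the work of Hotchkiss \cite{Hotchkiss} and of
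B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} on quintics and quartics, Liang
and Xu \cite[Corollary~1.4]{LX} showed that a very general hypersurface in
$(\bP^N)^r$ is stably irrational when $r\geq 3$ and all $d_i\geq 2$. In our notation,
this is the inequality $\sirr(X)\geq 2$.

\subsection{Overview of the proof}

The lower bounds come from a general criterion, whose input we call a \emph{triple of
order $m$}. Roughly, it consists of a subvariety $B$ of covering gonality at least
$m$, equations $f_1,\dots,f_c$ for $B$, and polynomials $a_1,\dots,a_c$ which some
valuation of the function field of $B$ tells apart.

\subsubsection{The criterion}

Given a triple, we degenerate $X$ to the hypersurface
\begin{equation}
\label{eq:intro}
    a_1f_1^m+\dots+a_cf_c^m=0
\end{equation}
and blow up $B$. The new component of the special fiber is fibered over $B$. Over the
generic point of $B$, it meets the rest of the special fiber in the diagonal
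hypersurface $\sum a_jy_j^m=0$, which has no points of degree less than $m$.

Suppose that $X$ has a map of degree $\delta<m$ to projective space. Its generic
fiber is a zero-cycle, joined to a constant cycle by a rational curve in
$\Sym^\delta X$. After specialization, one point of this cycle lies over the generic
point of $B$. As the cycle moves along a chain of rational curves, that point cannot
leave the new component, because its degree is too small. Its image in $B$ cannot
move either, because of the bound on the gonality. So the cycle never becomes
constant, which is a contradiction.

Several ingredients appear in earlier work on stable rationality. Diagonal forms of
higher degree with monomial coefficients were used by Schreieder
\cite{Schreieder-torsion}. Keeping the degree low by using a form which is diagonal
only in nonlinear coordinates is due to Hotchkiss \cite{Hotchkiss}. Taking these to
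be normal coordinates along a subvariety, and then rescaling them, is the method of
\cite{BBPZ}. For the specialization of chains of rational curves, see
\cite{Kollar}.

\subsubsection{Sketch of the construction}

Consider multidegree $(m,m,m)$ in $(\bP^N)^3$, with $N$ large. Let $B$ be cut out by
$N-s$ general forms of each of the multidegrees $(1,1,0)$, $(0,1,1)$ and $(1,0,1)$,
where $s$ is about $(N-m)/2$. By adjunction, $B$ has covering gonality at least $m$.
The $m$th power of each equation leaves the degree in one factor unused, and we take
the coefficient $a_j$ to be a squarefree monomial in the coordinates of that factor.

To find the valuation, we specialize the equations until $B$ acquires a coordinate
subspace as a component. There the monomials are visibly independent. Checking
nonvanishing on such a special member is a device used in
\cite{Schreieder-slopes} and \cite{Hotchkiss}. The other cases use variants of this
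construction, except that for $m$ comparable to $N$ we take $B$ to be a product of
Fermat curves.

\subsection{Outline of the paper}

In \S\ref{sec:triples}, we define triples of order $m$ and prove the criterion. In
\S\ref{sec:construction}, we construct them. In \S\ref{sec:conclusion}, we deduce
Theorems~\ref{thm:equal} and~\ref{thm:unequal}.

\subsection{Notation and conventions}

Throughout, $k=\bigcup_q\bC(\!(\epsilon^{1/q})\!)$ is the field of Puiseux series. It
is abstractly isomorphic to $\bC$, so results on complex varieties apply over $k$.

We write $P=\bP^{n_1}\times\dots\times\bP^{n_r}$, and $A\subset P$ for the product of
the standard affine charts. \emph{Coordinates} always means the affine coordinates on
$A$. The multidegree $\deg f\in\bZ^r$ of a polynomial on $A$ records its degree in
each group of coordinates. Multidegrees are compared entry by entry, and sections of
$\cO_P(\bd)$ are identified with polynomials of multidegree $\leq\bd$. We write
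$\be_1,\dots,\be_r$ for the standard basis of $\bZ^r$, and $\one$ for its sum. It
suffices to take \emph{very general} to mean that the coefficients of the equation
are algebraically independent over $\bQ$.

The \emph{covering gonality} $\cg(B)$ of a variety $B$ of positive dimension is the
least integer $\gamma$ such that a general point of $B$ lies on a curve whose
normalization has gonality at most $\gamma$. It is a birational invariant. Recall
that if one curve dominates another, then its gonality is at least that of the other.

\section{Triples of order \texorpdfstring{$m$}{m}}
\label{sec:triples}

\subsection{The definition}

We say that nonzero elements $a_1,\dots,a_c$ of a field $K$ are \emph{separated} if
there is a valuation $v$ on $K$, of any rank, with the following property: for all
$i\neq j$, some homomorphism $v(K^\times)\to\bZ$ sends $v(a_i/a_j)$ to $1$.

\begin{definition}
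\label{def:triple}
    Fix a multidegree $\bd\geq\one$ and an integer $m\geq 2$. A \emph{triple of order
    $m$} for $(P,\bd)$ consists of a closed subvariety $B\subset A_k$ of positive
    dimension and codimension $c\geq 2$, and polynomials $f=(f_1,\dots,f_c)$ and
    $a=(a_1,\dots,a_c)$ on $A_k$, such that:
    \begin{enumerate}
        \item the $f_j$ generate the ideal of $B$ at its generic point, and
        $\deg(a_jf_j^m)\leq\bd$ for all $j$;
        \item the images of $a_1,\dots,a_c$ in $k(B)$ are nonzero and separated;
        \item $\cg(B)\geq m$.
    \end{enumerate}
\end{definition}

\begin{theorem}
\label{thm:criterion}
    If $(P,\bd)$ has a triple of order $m$, then a very general complex hypersurface
    $X\subset P$ of multidegree $\bd$ satisfies $\sirr(X)\geq m$.
\end{theorem}

Condition (2) is used through the following lemma.

\begin{lemma}
\label{lem:index}
    Let $K$ be a field of characteristic $0$, and let $a_1,\dots,a_c\in K^\times$ be
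    separated. Let $M$ be the function field of a $K$-variety with a smooth
    $K$-point. Then $\sum a_jy_j^m$ has no nontrivial zero over any extension of $M$
    of degree less than $m$.
\end{lemma}

\begin{proof}
    The smooth point gives an embedding $M\subset K(\!(t_1)\!)\cdots(\!(t_q)\!)$ over
    $K$. The valuation $v$ extends to the latter field, with value group
    $\bZ^q\times v(K^\times)$. Restricting to $M$, we see that the $a_j$ are still
    separated in $M$, by a valuation which we again call $v$.

    Suppose that $(y_j)$ is a nontrivial zero over a finite extension $M'/M$. Extend
    $v$ to $M'$, and let $\rho\leq[M':M]$ be the index of $v(M^\times)$ in
    $v(M'^\times)$. Two nonzero terms $a_iy_i^m$ and $a_jy_j^m$ must have the same
    value. Hence $\rho\cdot v(a_i/a_j)\in m\cdot v(M^\times)$. Applying a
    homomorphism to $\bZ$ which sends $v(a_i/a_j)$ to $1$, we find that $m$ divides
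    $\rho$.
\end{proof}

\subsection{Specializing maps of small degree}

We first recall the specialization of $R$-equivalence, cf.\ \cite{Kollar}. Two
$\kappa$-points of a scheme over a field $\kappa$ are \emph{directly linked} if they
are the images of two $\kappa$-points under a morphism from $\bP^1_\kappa$.

\begin{lemma}
\label{lem:specialize}
    Let $\cO$ be a discrete valuation ring with fraction field $L$ and residue field
    $\kappa$, and let $S$ be a projective $\cO$-scheme. If two points of $S(L)$ are
    directly linked, then their reductions are the ends of a finite sequence in
    $S(\kappa)$ whose consecutive terms are directly linked.
\end{lemma}

\begin{proof}
    The map $\bP^1_L\to S$ extends to a regular surface obtained from $\bP^1_\cO$ by
    finitely many blowups of closed points of the special fiber. On each intermediate
    surface, the reductions of the two $L$-points are joined by a chain of copies of
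    $\bP^1_\kappa$ meeting at $\kappa$-points. Indeed, blowing up an end or a node of
    the chain adds one copy of $\bP^1_\kappa$, and any other blowup leaves the chain
    unchanged. Now map the final chain to $S$.
\end{proof}

\begin{proposition}
\label{prop:no-small-map}
    Let $R=k[\![\pi]\!]$ and $F=k(\!(\pi)\!)$. Let $\cX$ be a flat projective
    $R$-scheme whose generic fiber $X$ is integral of dimension $q$. Suppose that we
    are given:
    \begin{itemize}
        \item reduced closed subschemes $E,E'$ which cover the special fiber $\cX_0$;
        \item a morphism $p\colon E\to\bar B$ to a projective $k$-variety of positive
        dimension with $\cg(\bar B)\geq m$;
        \item a point $\eta\in E$ over the generic point $\xi$ of $\bar B$, such that
        $\cO_{\cX,\eta}$ is a discrete valuation ring.
    \end{itemize}
    Assume that the $k(\bar B)$-scheme $W=p^{-1}(\xi)\cap E'$ has no point over any
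    extension of $\kappa(\eta)$ of degree less than $m$. Then every dominant rational
    map $X\dra\bP^q_F$ has degree at least $m$.
\end{proposition}

\begin{proof}
    Suppose that $\varphi\colon X\dra\bP^q_F$ is dominant of degree $\delta<m$. Let
    $L\subset F(X)$ be the function field of $\bP^q_F$. Then
    $\cO=\cO_{\cX,\eta}\cap L$ is a discrete valuation ring dominating $R$, and
    $\kappa(\eta)$ is a finite extension of its residue field $\kappa$. Therefore
    $\eta$ defines a closed point $y$ of $E_\kappa$. Its image $\beta$ is a closed
    point of $\bar B_\kappa$ which lies over $\xi$, and
    \begin{equation*}
        k(\bar B)\subset\kappa(\beta)\subset\kappa(\eta).
    \end{equation*}

    Let $S=\Sym^\delta(\cX/R)$. In characteristic $0$, its formation commutes with
    base change, and its points over a field are the effective zero-cycles of degree
    $\delta$. We call $z\in S(\kappa)$ \emph{anchored} if its support contains a point
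    of $E_\kappa$ which maps to $\beta$.

    The fibers of $\varphi$ define a morphism $\sigma\colon U\to S_F$ on a dense open
    subset $U\subset\bP^q_F$. Choose $u\in U(F)$, and restrict $\sigma$ to the line in
    $\bP^q_L$ through $u$ and the generic point. Since $S$ is proper, this shows that
    the closed point $\Spec F(X)$ of $X_L$ is directly linked in $S(L)$ to
    $\sigma(u)$. The reduction of the first cycle contains $y$, as one sees by
    extending the valuation of $\cO_{\cX,\eta}$ to a Galois closure of $F(X)/L$. So it
    is anchored. The reduction of $\sigma(u)$ is supported on $k$-points. As
    $\dim\bar B>0$, it is not anchored. By Lemma~\ref{lem:specialize}, we obtain a
    contradiction from the following claim.

    \smallskip
    \emph{Claim.} Let $\gamma\colon\bP^1_\kappa\to S_\kappa$ be a morphism. If
    $\gamma(t)$ is anchored for one $t\in\bP^1(\kappa)$, then it is anchored for every
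    $t\in\bP^1(\kappa)$.
    \smallskip

    Lift $\gamma$ to a morphism from a normal integral curve, finite over
    $\bP^1_\kappa$, to the $\delta$-fold product of $(\cX_0)_\kappa$. Its $\delta$
    coordinates sweep out integral curves in $\bP^1_\kappa\times(\cX_0)_\kappa$. Each
    of these is finite and surjective of degree at most $\delta$ over $\bP^1_\kappa$,
    and the fiber of their union over $t$ is the support of $\gamma(t)$. Let $y_1$ be
    a point of some $\gamma(t)$, $t\in\bP^1(\kappa)$, which lies on $E_\kappa$ and
    maps to $\beta$. Let $\Gamma$ be one of these curves passing through $(t,y_1)$.

    We have $[\kappa(y_1):\kappa(\beta)]\leq\delta<m$. So a compositum of
    $\kappa(y_1)$ and $\kappa(\eta)$ over $\kappa(\beta)$ has degree less than $m$
    over $\kappa(\eta)$. If $y_1$ lay on $E'_\kappa$, then $W$ would have a point over
    this compositum, contrary to our assumption. Hence $y_1\notin E'_\kappa$. Since
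    $\Gamma$ is irreducible, it maps into $E_\kappa$. We obtain a morphism
    $\Gamma\to\bar B_\kappa$ whose image contains $\beta$.

    Suppose that this morphism is not constant. A geometric component of the
    normalization of $\Gamma$ is then a curve over $\bar\kappa$ of gonality at most
    $\delta$, with a nonconstant map to $\bar B_{\bar\kappa}$ whose image contains a
    point over $\xi$. Spread it out over a $k$-variety. We get a family of curves of
    gonality at most $\delta$ which dominates $\bar B$, and whose general member is
    not contracted. This contradicts $\cg(\bar B)\geq m$.

    Thus all of $\Gamma$ maps to $\beta$. Since $\Gamma$ surjects onto
    $\bP^1_\kappa$, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

Let $(B,f,a)$ be a triple of order $m$, and put $K=k(B)$. Let $k_0\subset k$ be a
finitely generated field containing the coefficients of all $a_j$ and $f_j$. Choose a
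section $G$ of $\cO_P(\bd)$ over $k$ whose coefficients are algebraically independent
over $k_0$. Over $R=k[\![\tau]\!]$, consider the hypersurface in $P_R$ of multidegree
$\bd$ defined by
\begin{equation}
\label{eq:family}
    \Phi=\sum_{j=1}^c a_jf_j^m-\tau^m a_1+\tau^{m+1}G.
\end{equation}
The coefficients of $\Phi$ are algebraically independent over $k_0(\tau)$, hence over
$\bQ$. In particular, the generic fiber $X$ is smooth and geometrically integral. The
degree of irrationality does not change under extensions of algebraically closed
fields. So it suffices to show, for each $s\geq 0$ and each finite extension
$F=k(\!(\pi)\!)$ of $k(\!(\tau)\!)$, that $X_F\times\bP^s$ has no dominant rational
map of degree less than $m$ to a projective space of the same dimension.

Let $\bar B$ be the closure of $B$ in the special fiber of $P_R$, and $\xi$ its
generic point. Blow up $P_R$ along $\bar B$, and let $\cX$ be the closure of $X$ in
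the blowup. Let $E$ and $E'$ be the reduced intersections of $\cX$ with the
exceptional divisor and with the strict transform of $\{\tau=0\}$, respectively. They
cover the special fiber of $\cX$, and $E$ maps to $\bar B$.

The elements $\tau,f_1,\dots,f_c$ form a regular system of parameters of $P_R$ at
$\xi$. So the fiber of the blowup over $\xi$ is $\bP^c_K$, with corresponding
coordinates $[w:y_1:\dots:y_c]$, and the strict transform of $\{\tau=0\}$ meets it in
$\{w=0\}$. The leading form of $\Phi$ at $\xi$ is $\sum a_jy_j^m-a_1w^m$. It is not
divisible by $w$, so $\Phi$ is not divisible by $\tau$, and $\cX$ is the strict
transform of $\{\Phi=0\}$. The fiber of $\cX$ over $\xi$ is therefore
\begin{equation*}
    Y=\Bigl\{\,\sum a_jy_j^m=a_1w^m\Bigr\}\subset\bP^c_K,
\end{equation*}
and its intersection with $E'$ is
\begin{equation*}
    W=\Bigl\{\,\sum a_jy_j^m=0\Bigr\}\subset\bP^{c-1}_K .
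\end{equation*}
As $c\geq 2$, the variety $Y$ is smooth and geometrically integral. It has the
$K$-point $[1:1:0:\dots:0]$. On the chart $f_j=\tau y_j$ over the local ring at $\xi$,
the scheme $\cX$ is defined by $\sum a_jy_j^m-a_1+\tau G$. So the local ring of the
special fiber at the generic point of $Y$ is the field $K(Y)$.

Now base change $\cX$ to $k[\![\pi]\!]$, which does not change the special fiber, and
take the product with $\bP^s$. Let $\eta$ be the generic point of $Y\times\bP^s$. The
maximal ideal of the local ring at $\eta$ is generated by $\pi$, so this ring is a
discrete valuation ring. By Lemma~\ref{lem:index}, $W\times\bP^s$ has no point over an
extension of $\kappa(\eta)=K(Y\times\bP^s)$ of degree less than $m$. We conclude by
Proposition~\ref{prop:no-small-map}.
\qed

\section{The construction}
\label{sec:construction}

\subsection{Setup}

From now on, $P=(\bP^N)^{r-1}\times\bP^n$ with $r\geq 2$ and $n\geq N$. Fix $m\geq 2$
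and a multidegree $\bd=(d_1,\dots,d_r)\geq m\one$, and put
\begin{equation*}
    t=N-m+1,\qquad s=\lfloor t/2\rfloor,\qquad
    g_m=\prod_{i=1}^{r-1}\binom{t}{\leq d_i}.
\end{equation*}
These numbers will be used under the hypothesis
\begin{equation}
\label{eq:N-large}
    N\geq m+2\log_2m+6 .
\end{equation}
The goal of this section is the following:

\begin{theorem}
\label{thm:existence}
    The pair $(P,\bd)$ has a triple of order $m$ in each of the following cases.
    \begin{enumerate}[label=(\alph*)]
        \item \eqref{eq:N-large} holds, $n+m\leq g_m$, and either $r\geq 3$ or some
        $d_i>m$.
        \item \eqref{eq:N-large} holds, $d_r>m$, and $n<2^{(r-1)N-1}$.
        \item $r\geq 3$, $n=N\geq 400$, and $m<4N$.
    \end{enumerate}
\end{theorem}

We begin by counting the available squarefree monomials.

\begin{lemma}
\label{lem:count}
    If \eqref{eq:N-large} holds, then $N\leq 2s+m$ and
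    \begin{equation*}
        \binom{s}{\leq m}\geq 1+s+2m,\qquad g_m\geq\binom{t}{\leq m}\geq N+3m+2 .
    \end{equation*}
\end{lemma}

\begin{proof}
    We have $2s\geq t-1=N-m$, and hence $s\geq\log_2m+3\geq 4$. A set with $s$
    elements has at least $2m$ subsets of size between $2$ and $m$. Indeed, if
    $s\leq m$, their number is $2^s-s-1\geq 7m-1$. If $s>m$, it is at least
    $\binom{s}{2}\geq 2(s-1)\geq 2m$. Since $t\geq 2s$, a set with $t$ elements has at
    least $4m$ such subsets. Finally, $1+t+4m=N+3m+2$.
\end{proof}

\subsection{Monomial systems}

Cases (a) and (b) reduce to finding the following combinatorial data.

\begin{definition}
\label{def:system}
    A \emph{monomial system} is a partition of the coordinates on $A$ into
    \emph{free} ones $u_1,\dots,u_b$ and \emph{bound} ones $x_1,\dots,x_c$, with
    $b\geq 1$ and $c\geq 2$, together with the following data for each bound
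    coordinate $x_j$:
    \begin{itemize}
        \item an \emph{equation} $f_j^0=x_j-\nu_j$, where $\nu_j$ is zero or a
        monomial in $u_1,\dots,u_b,x_1,\dots,x_{j-1}$;
        \item a \emph{weight} $\delta_j\in\{0,1\}^r$ with $\deg f_j^0\leq\delta_j$;
        \item a \emph{coefficient} $a_j$, which is a monomial with
        $\deg a_j+m\delta_j\leq\bd$.
    \end{itemize}
    These are subject to two conditions:
    \begin{enumerate}[label=(M\arabic*)]
        \item On $\{f_1^0=\dots=f_c^0=0\}\cong\bA^b$, the $a_j$ restrict to pairwise
        distinct squarefree monomials in $u_1,\dots,u_b$.
        \item The integers $k_i=\sum_j(\delta_j)_i-n_i-1$ are all nonnegative, and
        $k_i\geq m-2$ for all $i$ with at most one exception.
    \end{enumerate}
\end{definition}

The weight $\delta_j$ may be larger than the multidegree of $f_j^0$. This is what
allows a perturbation of the rational variety $\bA^b$ to have large covering gonality.

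\begin{proposition}
\label{prop:system}
    If $(P,\bd)$ has a monomial system, then it has a triple of order $m$.
\end{proposition}

\begin{proof}
    The line bundles $\cO_P(\delta_j)$ are globally generated. By Bertini's theorem,
    they have complex sections $f_j^1$ whose common zero scheme is smooth of
    codimension $c$, or empty. Put
    \begin{equation*}
        f_j=f_j^0+\epsilon f_j^1=\epsilon\,(f_j^1+\epsilon^{-1}f_j^0).
    \end{equation*}
    The condition just stated is open, and $\epsilon^{-1}$ is transcendental over
    $\bC$. So the zero scheme $V\subset P_k$ of the sections $f_j$ of
    $\cO_P(\delta_j)$ is also smooth of codimension $c$, or empty.

    The Jacobian matrix of the $f_j^0$ with respect to the bound coordinates is
    triangular, with ones on the diagonal. By Hensel's lemma, we can solve the
    equations $f_j=0$ for $x_1,\dots,x_c$ in $\bC(u_1,\dots,u_b)[\![\epsilon]\!]$,
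    lifting the solution of the equations $f_j^0=0$. This gives a point of $V\cap A_k$
    over the extension
    \begin{equation*}
        \Lambda=\bigcup_q\bC(u_1,\dots,u_b)(\!(\epsilon^{1/q})\!)
    \end{equation*}
    of $k$. The elements $u_1,\dots,u_b\in\Lambda$ are algebraically independent over
    $k$, because their residues are algebraically independent over $\bC$. Since
    $\dim P=b+c$, our point is the generic point of a component $\bar B$ of $V$. Put
    $B=\bar B\cap A_k$. Then $k(B)\subset\Lambda$, and condition (1) of
    Definition~\ref{def:triple} holds.

    Compose the $\epsilon$-adic valuation of $\Lambda$ with the lexicographic monomial
    valuation of $\bC(u_1,\dots,u_b)$. This gives a valuation $v$ with value group
    $\bQ\times\bZ^b$. By (M1), the values $v(a_j)$ are distinct elements of
    $\{0\}\times\{0,1\}^b$. For $i\neq j$, one of the last $b$ entries of $v(a_i/a_j)$
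    is therefore $\pm1$. This proves condition (2).

    For condition (3), we use \cite[Theorem~1.10]{BDELU}: if the canonical bundle of a
    smooth projective variety separates all subschemes of length $p+1$ in some dense
    open subset, then the covering gonality is at least $p+2$. By adjunction,
    $\omega_{\bar B}=\cO(k_1,\dots,k_r)|_{\bar B}$. If all $k_i\geq m-2$, this bundle
    separates all subschemes of length $m-1$, and we are done.

    Suppose instead that there is one exceptional index $i$. Let $\psi$ be the
    projection of $V$ to the product of the other factors. Each $f_j$ has degree at
    most one in the $i$th factor, so the fibers of $\psi$ are linear spaces. The
    components of $V$ are disjoint, so every fiber which meets $\bar B$ lies in it.
    Since all $k_l\geq 0$, the bundle $\omega_{\bar B}$ is globally generated, and
    $\bar B$ is not uniruled. Hence $\psi|_{\bar B}$ is birational onto its image, and
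    is an immersion on a dense open subset. As $k_l\geq m-2$ for $l\neq i$ and
    $k_i\geq0$, the bundle $\omega_{\bar B}$ separates subschemes of length $m-1$ in
    this open subset. Again $\cg(B)\geq m$.
\end{proof}

In \S\S\ref{ssec:three}--\ref{ssec:exponential} we assume \eqref{eq:N-large}, and we
use Lemma~\ref{lem:count} without further comment. Unless we say otherwise, the
equation of a bound coordinate $x_j$ is $f_j^0=x_j$.

\subsection{Three or more factors}
\label{ssec:three}

We prove Theorem~\ref{thm:existence}(a) for $r\geq 3$.

Suppose first that $n\leq 2N+2m$. We read the indices of the factors modulo $r$. In
each factor, declare the first $s$ coordinates to be free. Let $\mathcal{M}_i$ be the
set of nonconstant squarefree monomials of degree at most $m$ in the free coordinates
of the $i$th factor. It has at least $s+2m\geq N-s$ elements.
\begin{itemize}
    \item The next $N-s$ coordinates of the $i$th factor get weight
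    $\be_i+\be_{i+1}$, and distinct coefficients from $\mathcal{M}_{i+2}$.
    \item The remaining $n-N$ coordinates of the last factor get weight $\be_r$. Their
    coefficients are distinct products of an element of $\mathcal{M}_1$ and an element
    of $\mathcal{M}_2$. There are enough of these, as
    $n-N\leq 2s+3m\leq(s+2m)^2$.
\end{itemize}
Since $r\geq 3$, each coefficient involves only factors in which the weight is zero.
Hence $\deg a_j+m\delta_j\leq m\one\leq\bd$. Condition (M1) is clear. Condition (M2)
holds because $k_i=N-2s-1\geq m-2$ for every $i$.

Suppose next that $n>2N+2m$. Choose one coordinate $x$ of the first factor. Declare
$x$ and the coordinates of the last factor to be bound, and all others to be free.
There are $n+1$ bound coordinates, and each of the first $r-1$ factors has at least
$N-1\geq t$ free coordinates.
\begin{itemize}
    \item We give $N+m-1$ coordinates of the last factor the weight $\one-\be_1$.
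    Their coefficients are distinct nonconstant squarefree monomials of degree at most
    $m$ in the free coordinates of the first factor.
    \item We give $x$ and $N+m-2$ further coordinates of the last factor the weight
    $\one-\be_2$. Their coefficients are chosen in the same way from the second
    factor.
    \item The other bound coordinates get weight $\be_r$. Their coefficients are
    distinct squarefree monomials in the free coordinates, of multidegree at most
    $(d_1,\dots,d_{r-1},0)$, which have not yet been used.
\end{itemize}
The last step is possible because there are at least $g_m\geq n+1$ such monomials in
total. So (M1) holds. We have $k_r=0$, and $k_i\geq m-2$ for $i<r$, which is (M2).

In both cases, we conclude by Proposition~\ref{prop:system}.

\subsection{Two factors}
\label{ssec:two}

With two factors, an equation of weight $\one$ may leave room only for a linear
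coefficient. We therefore arrange for single coordinates to restrict to many different
monomials.

Given free coordinates $u_1,\dots,u_b$ and an integer $\ell<2^b$, list the subsets of
$\{1,\dots,b\}$ in order of nondecreasing size, and let $\cI$ consist of the first
$\ell+1$. Then $\cI$ is closed under taking subsets. Take $\ell$ coordinates in a
factor which contains no free coordinates and in which $\bd$ has degree greater than
$m$. Label them $x_I$, for the nonempty $I\in\cI$, and put $x_\emptyset=1$. For each
nonempty $I$, choose $\alpha\in I$, and give $x_I$ the equation, weight and
coefficient
\begin{equation}
\label{eq:block}
    f_I^0=x_I-u_\alpha x_{I\setminus\{\alpha\}},\qquad \delta_I=\one,\qquad a_I=x_I .
\end{equation}
Then $a_I$ restricts to $u^I=\prod_{\alpha\in I}u_\alpha$. We call this a \emph{block
of length $\ell$}. It does not use the coefficient $u^\emptyset=1$.

We now prove Theorem~\ref{thm:existence}(a) for $r=2$. Write $\{1,2\}=\{i,l\}$ with
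$d_i>m$. Declare $t$ coordinates $u_1,\dots,u_t$ of the $l$th factor to be free, so
that there are $n+m-1$ bound coordinates.
\begin{itemize}
    \item We make $N$ coordinates of the $i$th factor into a block of length $N$. The
    family $\cI$ contains all singletons, and its members have size at most $m$.
    \item One bound coordinate of the $l$th factor gets weight $\one$ and coefficient
    $1$. It exists because $t<N$.
    \item Each remaining coordinate gets weight $\be_1$ or $\be_2$, according to its
    factor.
\end{itemize}
To the coordinates in the last group we assign distinct subsets $I\notin\cI$. At most
$m-2$ of them lie in the first factor, and to these we assign subsets of size at most
$m$. To those in the second factor we then assign subsets of size at most $d_1$. This
is possible because $\binom{t}{\leq d_1}=g_m\geq n+m-1$. The coefficient of the
coordinate labeled $I$ is $\prod_{\alpha\in I}u_\alpha$ if it lies in the $i$th
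factor, and $\prod_{\alpha\in I}x_{\{\alpha\}}$ if it lies in the $l$th factor. In
either case, the coefficient involves only the other factor, satisfies the degree
bound, and restricts to $u^I$. So (M1) holds. Finally,
\begin{align*}
    k_i&=(N+1)+(n_i-N)-n_i-1=0,\\
    k_l&=(N+1)+(n_l-t-1)-n_l-1=m-2,
\end{align*}
which is (M2). We conclude by Proposition~\ref{prop:system}.

\subsection{The exponential range}
\label{ssec:exponential}

We prove Theorem~\ref{thm:existence}(b). If $n<N+m-2$, then $n+m\leq g_m$, and case
(a) applies. So assume that $n\geq N+m-2$.

Choose one coordinate $x$ of the first factor, and declare the other $b=(r-1)N-1$
coordinates of the first $r-1$ factors to be free. Since $n<2^b$ and $d_r>m$, we can
make all coordinates of the last factor into a block of length $n$. We give $x$ the
weight $\one$ and the coefficient $1$. Then (M1) holds. All $n+1$ weights equal
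$\one$, so $k_r=0$, and $k_i=n-N\geq m-2$ for $i<r$. We conclude by
Proposition~\ref{prop:system}.

\subsection{Large degrees}
\label{ssec:large}

It remains to prove Theorem~\ref{thm:existence}(c). If $m\leq N/2$, then
\eqref{eq:N-large} holds, and case (a) applies by Lemma~\ref{lem:count}. So assume
that $N/2<m<4N$. Put $b=\lceil\log_2N\rceil$ and $\ell=b+2$. Then
\begin{equation*}
    b\leq m<2^\ell,\qquad 4b\ell\leq N .
\end{equation*}
For the last inequality, note that $4b\ell=396$ if $b=9$, and $4b\ell\leq 2^{b-1}<N$
if $b\geq 10$.

Consider $4\ell$ variables $u_j,v_j,u_j',v_j'$, with $0\leq j<\ell$, and the $4\ell-1$
equations
\begin{equation}
\label{eq:fermat}
\begin{gathered}
    u_j'=u_j,\quad v_j'=v_j\qquad(0\leq j<\ell),\\
    u_{j+1}=u_ju_j',\quad v_{j+1}=v_jv_j'\qquad(0\leq j<\ell-1),\\
    u_{\ell-1}u_{\ell-1}'+v_{\ell-1}v_{\ell-1}'=1 .
\end{gathered}
\end{equation}
They define a scheme isomorphic to the affine Fermat curve
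$C=\{u_0^{2^\ell}+v_0^{2^\ell}=1\}$, whose gonality is $2^\ell-1\geq m$.

For each $i$ modulo $r$, we take $b$ copies of \eqref{eq:fermat}, placing the unprimed
variables in the $i$th factor and the primed variables in the $(i+1)$st. This uses
$4b\ell$ coordinates of each factor, and we set the other coordinates equal to zero.
These equations $f_j$ cut out a smooth subvariety $B\cong C^{rb}$ of $A_k$, and their
number is its codimension. Every curve in $B$ dominates one of the copies of $C$, so
$\cg(B)\geq m$.

Let the $i$th group of equations consist of the $b$ copies of \eqref{eq:fermat} with
index $i$ and the unused coordinates of the $i$th factor. It has $N-b$ members, all of
multidegree at most $\be_i+\be_{i+1}$. We give them as coefficients distinct
nonconstant squarefree monomials in the $b$ variables $u_0$ of the $(i+2)$nd factor.
There are $2^b-1\geq N-b$ such monomials, and they have degree at most $b\leq m$. As
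$r\geq 3$, we get $\deg(a_jf_j^m)\leq m\one\leq\bd$.

The $rb$ variables $u_0$ form a regular system of parameters at the point of $B$ where
$(u_0,v_0)=(0,1)$ in every copy of $C$. The associated lexicographic valuation
$k(B)^\times\to\bZ^{rb}$ sends the $a_j$ to distinct vectors with entries in
$\{0,1\}$. So the $a_j$ are separated, and $(B,f,a)$ is a triple of order $m$. This
completes the proof of Theorem~\ref{thm:existence}.
\qed

\section{Conclusion}
\label{sec:conclusion}

We record the elementary upper bounds, and then prove the two theorems of the
introduction.

\begin{lemma}
\label{lem:upper}
    Let $X\subset(\bP^N)^{r-1}\times\bP^n$ be a general hypersurface of multidegree
    $(d_1,\dots,d_r)\geq\one$, where $n\geq N\geq 2$. Then $\irr(X)\leq\min_id_i$. If
    $d_r\geq 2$ and $n\geq h=\prod_{i<r}\binom{N+d_i}{d_i}$, then
    $\irr(X)\leq d_r-1$.
\end{lemma}

\begin{proof}
    Projection from a general point of the $i$th factor gives a map of degree $d_i$
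    from $X$ to a product of projective spaces. This proves the first bound.

    For the second, view the equation of $X$ as a form on $(\bP^N)^{r-1}$. Its $h$
    coefficients are forms on $\bP^n$, and they have a common zero $p$ when $n\geq h$.
    The generic fiber of $X\to(\bP^N)^{r-1}$ is a smooth hypersurface of degree $d_r$
    containing $p$. So projection from $p$ has degree $d_r-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equal}]
    Let $m=\min d_i$. By Lemma~\ref{lem:upper}, $\sirr(X)\leq\irr(X)\leq m$, which
    settles the case $m=1$. If $2\leq m<4N$, then $\sirr(X)\geq m$ by
    Theorems~\ref{thm:existence}(c) and~\ref{thm:criterion}. If $m\geq 4N$, then
    $\irr(X)=m$ by the theorem \eqref{eq:SU} of Stapleton and Ullery.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unequal}]
    The upper bounds follow from Lemma~\ref{lem:upper}. For the lower bounds, by
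    Theorem~\ref{thm:criterion}, it suffices to find a triple whose order $m$ is the
    claimed value. In every case $m\leq\mu$, so \eqref{eq:N-large} holds.

    For (1), apply Theorem~\ref{thm:existence}(b) with $m=d$. For the first case of
    (2), apply Theorem~\ref{thm:existence}(a) with $m=e$, noting that $g_e=g$. In the
    second case of (2), there is nothing to prove if $e=2$. If $e\geq 3$, apply
    Theorem~\ref{thm:existence}(b) with $m=e-1$.
\end{proof}

\end{document}
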